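\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Pp}{\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Gaussian Power without Gaussian Data:\\ A Transfer Theorem for All Tests of a High-Dimensional Mean}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
Optimal tests for a high-dimensional mean are usually derived for Gaussian data with a known covariance matrix, and are then extended to other data one statistic at a time. This paper makes the extension for all tests at once. Any Gaussian test is converted explicitly into a test that uses only an upper bound $\Sigma_0$ on the covariance. With no further moment assumption, both error probabilities grow by a factor of at most four, up to an exponentially small term. If the one-dimensional projections have bounded third moments, the Gaussian power function is reproduced up to $o(1)$. Neither bound involves the dimension $p$, and the sample size $n$ grows only by the factor $1+\mu'\Sigma_0^{-1}\mu+o(1)$, where $\mu$ is the mean. It follows that the Gaussian law is asymptotically least favorable for every set of alternatives, when $p=o(n^2)$ under arbitrary dependence and when $\log p=o(n)$ under independent components. The second condition is shown to be necessary. In the first case, an unknown covariance can be replaced by any estimator that is consistent in relative operator norm.

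\section{Introduction}

Genomic and financial studies often record thousands of variables on a modest number of subjects, and a first question is whether a treatment has moved any of them. Let $X_1,\dots,X_n$ be independent copies of a vector $X\in\R^p$ with law $F$, mean $\mu$ and covariance $\Sigma$. The hypotheses are
\begin{equation}\label{hyp}
H_0:\mu=0\quad\mbox{vs}\quad H_a:\mu\neq0 .
\end{equation}

Hotelling's $T^2$ statistic is undefined for $p\ge n$. Its replacements include sum-of-squares tests (Bai and Saranadasa, 1996; Chen and Qin, 2010), maximum tests (Cai, Liu and Xia, 2014) and higher criticism (Donoho and Jin, 2004; Hall and Jin, 2010). Which of them is best depends on the alternative. The answer is understood mainly in an oracle model, in which $F$ is Gaussian and $\Sigma$ is known; see Ingster and Suslina (2003), Kotekal and Gao (2021), and Abdalla, Paouris and Vershynin (2026).

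Li, Qiu and Li (2017) asked whether the power of such an oracle can be attained from data. They proposed a Neighborhood-Assisted $T^2$ test to match the population Hotelling test when $\Sigma^{-1}$ is bandable, and they identified two obstacles. First, their non-Gaussian analysis needed independent components, exponential moments and $p=o(n^2)$, and they asked whether the last condition could be relaxed. Second, when a generic estimator of $\Sigma^{-1}$ is plugged in, their bound on the accumulated error grows like $\sqrt p$ times the estimation error.

Similar obstacles occur throughout the subject, because the usual route to the oracle is a normal approximation for the sample mean. Such approximations hold only over special rejection regions. Examples are convex sets and balls when $p$ grows slowly (Bentkus, 2003; Fang and Koike, 2024), and rectangles under tail conditions (Chernozhukov, Chetverikov and Kato, 2017) or after winsorizing (Kock and Preinerstorfer, 2025). Other statistics have needed their own analyses. See Delaigle, Hall and Jin (2011) for higher criticism, Chen, Li and Zhong (2019) for thresholding, and Li, Pan and Zhou (2026) for $T^2$ itself. For estimation in general norms, Lugosi and Mendelson (2019) and Bartl and Mendelson (2025) obtain sub-Gaussian guarantees for heavy-tailed data, up to constant factors. To our knowledge, it has not been known whether the Gaussian power is attainable for a general set of alternatives.

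We show that it is, by a construction that applies to any measurable test. The results are as follows.
\begin{itemize}
\item Under a covariance bound alone, the errors of any oracle test can be matched within a factor of four (Theorem 1). Under a third-moment bound, its power can be matched up to $o(1)$ (Theorem 2). These results hold in every dimension, for means whose Mahalanobis length per observation is small.
\item The restriction on the mean can be removed when $p=o(n^2)$ under arbitrary dependence, and when $\log p=o(n)$ under independent components (Theorem 3). The Gaussian maximin power is then also the nonparametric one, for every set of alternatives, up to a factor $1+o(1)$ in the sample size.
\item The condition $\log p=o(n)$ is necessary (Theorem 4).
\item Errors in an estimated covariance do not accumulate, whatever the test (Theorem 5).
\end{itemize}

The idea is to estimate the oracle's \emph{power function} without bias, instead of applying the oracle's test to the sample mean. Its ingredients are classical: unbiased multilinear statistics (Halmos, 1946), the correspondence between Poisson and Gaussian chaos (Dynkin and Mandelbaum, 1983; Last and Penrose, 2011), and the invariance principle for multilinear polynomials (Rotar', 1979; Mossel, O'Donnell and Oleszkiewicz, 2010). The closest ideas that we know concern specified noise laws. Kunisky (2024) proves universality of low-degree detection thresholds across entrywise noise channels. Lou, Bresler and Pananjady (2024) use signed kernels to map particular location families to Gaussian ones. Here the noise law is unknown, it may be dependent across coordinates, and the test is arbitrary.

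Section 2 introduces oracle tests and a transform of them. Section 3 constructs the data-driven test and states the main theorems. Section 4 gives extensions, including the answer to the question of Li, Qiu and Li for sum-of-squares tests. Section 5 discusses limitations. Proofs are in the Appendix.

\section{Oracle Testing Procedures}

Throughout, $Z\sim N(0,I_p)$, inequalities between matrices refer to the positive semidefinite order, and $C$ denotes an absolute constant.

Let $\Sigma_0=\Gamma\Gamma'$ with $\Gamma$ a known invertible matrix. An oracle with $m$ observations from $N(\mu,\Sigma_0)$ can reduce them to
\[
\sqrt m\,\Gamma^{-1}\bar X\sim N(\theta,I_p),\qquad \theta=\sqrt m\,\Gamma^{-1}\mu .
\]
We allow $m$ to be any positive number. An \emph{oracle test} is any Borel function $\phi:\R^p\to[0,1]$, and its power function is $\beta_\phi(\mu)=\E\phi(Z+\theta)$.

Fix a level $\alpha\in(0,1)$. For $\Theta\subset\R^p$, let $\beta^*(\Theta,V)$ be the maximin power over $\Theta$ of level-$\alpha$ tests of (\ref{hyp}) based on one observation from $N(\mu,V)$. It is nonincreasing in $V$, since noise can always be added.

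For $f$ with $\E f(Z)^2<\infty$, put $\bar f(\theta)=\E f(Z+\theta)$. For a finite collection of points $\omega=\{x_1,\dots,x_N\}$, with repetitions allowed, define
\begin{equation}\label{T}
\T f(\omega)=\sum_{S\subset\{1,\dots,N\}}D^{|S|}\bar f(0)[x_i:i\in S].
\end{equation}
Here $D^k\bar f(0)$ is the $k$th derivative, viewed as a symmetric $k$-linear form. In operator notation, $\T f(\omega)=\prod_i(1+x_i'\nabla)\bar f(0)$. The map $\T$ is linear and $\T1=1$.

For $f(y)=y'Ay-\tr A$ with $A$ symmetric, we get $\T f=\sum_{i\ne j}x_i'Ax_j$. Thus (\ref{T}) extends to all statistics the removal of diagonal terms used by Chen and Qin (2010).

Suppose that $\omega$ is a Poisson process on $\R^p$ whose intensity $\nu$ has finite mass and finite second moments. Write
\[
\theta=\int x\,\nu(dx),\qquad M=\int xx'\,\nu(dx).
\]

\noindent\textbf{Proposition 1.} {\it If $M\le I_p$, then for every bounded Borel function $f$,}
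\[
\E\,\T f(\omega)=\E f(Z+\theta),\qquad \E\{\T f(\omega)\}^2\le \E f(Z+\theta)^2 .
\]

So $\T\phi$ has the mean of the oracle test and no larger variance. It is not yet a test, because it can leave $[0,1]$. The next result says that when the points are small, truncation hardly changes its mean. Let $\cl(t)=\min\{1,\max(0,t)\}$.

\medskip
\noindent\textbf{Proposition 2.} {\it Let $0<\epsilon<1$ and $\tau>0$. Suppose that $M\le(1-\epsilon)I_p$ and $\int|u'x|^3\nu(dx)\le\tau|u|^3$ for all $u$. Then for every oracle test $\phi$,}
\[
\big|\E\cl\{\T\phi(\omega)\}-\E\phi(Z+\theta)\big|\le C\tau^{\epsilon/12}.
\]

The bound depends neither on $p$ nor on any regularity of $\phi$, and $\T\phi$ does not depend on $\nu$.

\section{Data-Driven Testing Procedure}

\subsection{Test Statistic}

We use the following conditions on $F$.

\medskip
(C1). $\Sigma\le\Sigma_0$. The coordinates of $\Gamma^{-1}X$ are divided into $B$ known, mutually independent blocks of size at most $d$.

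\medskip
(C2). For a constant $\kappa\ge2$, $\E|u'(X-\mu)|^3\le\kappa^3(u'\Sigma_0u)^{3/2}$ for all $u\in\R^p$.

\medskip
The main case is $B=1$ and $d=p$, in which (C1) is only a covariance bound and the dependence is arbitrary. The case $B=p$ and $d=1$ is that of independent components. Condition (C2) involves only one-dimensional projections. By (\ref{rio}) below, it holds for linear models whose independent components have bounded standardized third moments.

Let $\Pi_b$ be the coordinate projection onto block $b$, and put
\[
\delta=\max_{b\le B}|\Pi_b\Gamma^{-1}\mu| .
\]
For $B=1$ we have $\delta^2=\mu'\Sigma_0^{-1}\mu$. This is the effect size of a single observation, so $\delta$ can be small while $n\delta^2$ is very large.

Given an oracle test $\phi$ for sample size $m$, choose $0<\epsilon<1/2$ and put $\lambda=(1-\epsilon)n$.
\begin{itemize}
\item[] Step 1: Draw independent Poisson$(\lambda)$ variables $N_1,\dots,N_B$. If any of them exceeds $n$, set $T=0$ and stop.
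\item[] Step 2: Let $\omega$ consist of the points $(\sqrt m/\lambda)\Pi_b\Gamma^{-1}X_i$ for $i\le N_b$ and $b\le B$.
\item[] Step 3: Set $T=\T\phi(\omega)$.
\end{itemize}
One may reject when $T>1/2$, or reject with probability $\cl(T)$. Both rules depend only on $\phi$, $m$, $\epsilon$, $\Gamma$ and the blocks.

\subsection{Main Results}

The first two theorems hold for all $n$ and $p$ and for every oracle test $\phi$. They assume
\begin{equation}\label{cost}
m(1+\delta^2)\le(1-2\epsilon)n .
\end{equation}

\noindent\textbf{Theorem 1.} {\it Under (C1) and (\ref{cost}),}
\begin{align*}
\Pp_F(T>1/2)&\le4\beta_\phi(\mu)+Be^{-\epsilon^2n/2},\\
\Pp_F(T\le1/2)&\le4\{1-\beta_\phi(\mu)\}+Be^{-\epsilon^2n/2}.
\end{align*}

\noindent\textbf{Theorem 2.} {\it Under (C1), (C2) and (\ref{cost}),}
\[
\big|\E_F\cl(T)-\beta_\phi(\mu)\big|\le C(\kappa^6/n)^{\epsilon/24}+Be^{-\epsilon^2n/2}.
\]

Take $B=1$ and $\epsilon=(\log n)^{-1/2}$. The bound in Theorem 2 then tends to zero uniformly in $p$, $\phi$ and $F$. Thus the oracle's size is reproduced in every dimension. So is its power at all means with $\mu'\Sigma_0^{-1}\mu=o(1)$, using $n=\{1+o(1)\}m$ observations.

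Large values of $\delta$ can be dealt with in two ways: by centering at a pilot estimate, or by detecting them with a crude test. Let $\F$ be the class of all laws satisfying (C1) and (C2). In the asymptotic statements below, $\alpha$, $\kappa$ and $\eta$ are fixed, and all other quantities may vary with $n$.

\medskip
\noindent\textbf{Theorem 3.} {\it Let $0<\eta<1$, and let $\phi$ be any oracle test for a sample size $m\le(1-\eta)n$.
\begin{itemize}
\item[(1).] If $d\log(2B)=o(n)$, there is a test $\psi$ based on $X_1,\dots,X_n$ such that
\[
\sup_{F\in\F}|\E_F\psi-\beta_\phi(\mu)|=o(1).
\]
\item[(2).] If $\sqrt d\log(2B)=o(n)$, there is a test $\psi$ such that, uniformly over $F\in\F$,
\[
\E_F\psi=\beta_\phi(0)+o(1)\ \mbox{ when }\mu=0,\qquad \E_F\psi\ge\beta_\phi(\mu)-o(1)\ \mbox{ for all }\mu .
\]
\end{itemize}
The $o(1)$ terms depend only on $n$, $d$, $B$, $\kappa$ and $\eta$. If (C2) is dropped in part (2), there is still a test with size at most $4\beta_\phi(0)+o(1)$ and type II error at most $4\{1-\beta_\phi(\mu)\}+o(1)$.}

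\medskip
Part (1) reproduces the entire power function, so it also covers arbitrary composite null hypotheses. Its condition is $p=o(n)$ under arbitrary dependence, while that of part (2) is $p=o(n^2)$. For independent components both conditions read $\log p=o(n)$.

Let $\beta^*_\F(\Theta)$ be the maximin power over $\{F\in\F:\mu\in\Theta\}$ of tests that have level $\alpha$ on $\{F\in\F:\mu=0\}$.

\medskip
\noindent\textbf{Corollary 1.} {\it If $\sqrt d\log(2B)=o(n)$, then for every $0<\eta<1$, uniformly over all nonempty sets $\Theta\subset\R^p$,}
\[
\beta^*\Big(\Theta,\frac{\Sigma_0}{(1-\eta)n}\Big)-o(1)\ \le\ \beta^*_\F(\Theta)\ \le\ \beta^*\Big(\Theta,\frac{\Sigma_0}{n}\Big).
\]

In this range of dimensions, every Gaussian minimax detection boundary is therefore a nonparametric boundary with the same constant. By the last sentence of Theorem 3, this is true even without (C2).

The next theorem shows that the condition for independent components is exact.

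\medskip
\noindent\textbf{Theorem 4.} {\it Let $\Gamma=I_p$, $d=1$ and $\liminf n^{-1}\log p>0$. Then there are $\eta>0$ and sets $\Theta$ such that}
\[
\beta^*\Big(\Theta,\frac{I_p}{(1-\eta)n}\Big)\to1\qquad\mbox{and}\qquad\beta^*_\F(\Theta)\to\alpha .
\]

In the example that proves Theorem 4, $\delta$ is an arbitrarily small constant, and the non-Gaussian problem needs at least $1+\delta^2/6+O(\delta^4)$ times as many observations as the Gaussian one. The term $\delta^2$ in (\ref{cost}) is thus of the right order as $\delta\to0$.

Theorem 2 also needs some condition like (C2). Let $p=1$ and $t>0$. Under the alternative let $X=t/\sqrt n$. Under the null, replace this value by $-\sqrt n/t$ with probability $t^2/(n+t^2)$, which gives mean zero and variance one. Any level-$\alpha$ test then has power at most $\alpha(1+t^2/n)^n\le\alpha e^{t^2}$. For small $t$ this is below the Gaussian power, which exceeds $\alpha$ by an amount of order $t$.

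\subsection{Choosing the Covariance Bound $\Sigma_0$}

The construction needs only an upper bound on $\Sigma$, so a slightly inflated estimate will serve. Let $\mathcal G$ be a class of laws, each of which has nonsingular $\Sigma$ and satisfies (C2) with $\Sigma$ in place of $\Sigma_0$.

\medskip
(C3). A positive definite estimator $\hat\Sigma$, based on the first $\lfloor\eta n\rfloor$ observations, satisfies $\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I_p\|_{\rm op}\to0$ in probability, uniformly over $\mathcal G$.

\medskip
No rate is required. Estimators of this kind for bandable and sparse matrices are studied by Bickel and Levina (2008) and, for heavy tails, by Avella-Medina et al.\ (2018).

\medskip
\noindent\textbf{Theorem 5.} {\it Let $0<\eta<1/4$, and assume (C3) and $p=o(n^2)$. For every set $\Theta$ there is a test $\psi$, depending on neither $F$ nor $\Sigma$, such that uniformly over $F\in\mathcal G$,}
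\begin{align*}
\E_F\psi&\le\alpha+o(1)&&\mbox{when }\mu=0,\\
\E_F\psi&\ge\beta^*\Big(\Theta,\frac{\Sigma}{(1-4\eta)n}\Big)-o(1)&&\mbox{when }\mu\in\Theta .
\end{align*}

The benchmark here is the best test for Gaussian data with the true $\Sigma$ known.

\section{Some Extensions}

\subsection{Two-Sample Case}

Consider independent samples of sizes $n_1\le n_2$, with means $\mu_1,\mu_2$ and covariance bounds $\Sigma_1,\Sigma_2$, each satisfying (C2). Put $a_1=\lceil1/\eta\rceil$, $a_2=\lfloor a_1n_2/n_1\rfloor$ and $n=\lfloor n_1/a_1\rfloor$. From disjoint groups of observations, form $n$ differences between an average of $a_1$ from the first sample and an average of $a_2$ from the second.

The differences are i.i.d.\ with mean $\mu_1-\mu_2$ and covariance at most $\Sigma_0=\Sigma_1/a_1+\Sigma_2/a_2$. By (\ref{rio}) they satisfy (C2) with constant $\sqrt2\kappa$. Moreover,
\[
\Sigma_0/n\le\{1-\eta-o(1)\}^{-1}(\Sigma_1/n_1+\Sigma_2/n_2).
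\]
Theorems 1--3 with $B=1$ therefore transfer every Gaussian test based on the difference of the sample means. The two populations need not have the same covariance or shape.

\subsection{Neighborhood Dependence}

Exactly independent blocks are not needed to reach exponential dimensions. A vector is $k$-dependent if, for each $j$, its first $j$ coordinates are independent of those with index greater than $j+k$.

\medskip
\noindent\textbf{Proposition 3.} {\it Let $1\le k<p$ and $k\log p=o(n)$. The conclusion of Theorem 3(1) holds for the class of laws that satisfy $\Sigma\le\Sigma_0$ and (C2) and for which $\Gamma^{-1}X$ is $k$-dependent.}

\subsection{Sum-of-Squares Tests in Any Dimension}

For a quadratic statistic, the Poisson sampling is unnecessary and the usual invariance argument suffices. We record this simpler case because it answers the question of Li, Qiu and Li (2017): the power of the population Hotelling test can be attained with no relation between $p$ and $n$. Let
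\[
U=\{2pn_1(n_1-1)\}^{-1/2}\sum_{i\ne j}X_i'\hat\Sigma^{-1}X_j ,
\]
where the sum is over the $n_1=n-\lfloor\eta n\rfloor$ observations not used in $\hat\Sigma$.

\medskip
\noindent\textbf{Proposition 4.} {\it Let $F\in\mathcal G$ and assume (C3). If $n,p\to\infty$ and $n\mu'\Sigma^{-1}\mu/\sqrt{2p}\to\Delta<\infty$, then $U\xrightarrow{d}N\{(1-\eta)\Delta,1\}$.}

\medskip
For Gaussian data with known $\Sigma$, the standardized population Hotelling statistic has the limit $N(\Delta,1)$.

\subsection{Estimation}

Suppose that a target $\vartheta(\mu)$ takes values in a closed convex set of diameter $D$ in a Euclidean space, and let $f$ be any oracle estimator with values in that set. Apply Steps 1--3 to each coordinate of $f$, and project the result onto the set to obtain $\hat\vartheta$. Under (C1) and (\ref{cost}), Proposition 1 applied to $f-\vartheta(\mu)$, together with the coupling in Section A.3, gives
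\[
\E_F|\hat\vartheta-\vartheta(\mu)|^2\le\E|f(Z+\theta)-\vartheta(\mu)|^2+D^2Be^{-\epsilon^2n/2}.
\]
Gaussian bounds on quadratic risk thus carry over with constant one under second moments alone.

\section{Discussion}

The proof of Proposition 2 explains why estimation errors do not accumulate. The statistic $T$ is close in distribution to what one would get by replacing the data with Gaussian data, adding exactly the noise that is missing from the covariance bound, and averaging $\phi$ over that noise. The missing covariance is unknown, and the statistic never has to estimate it. An error in the bound changes the variance of $T$ but, apart from the rare stop in Step 1, leaves its mean equal to $\beta_\phi(\mu)$.

Three limitations remain.
\begin{itemize}
\item The theorems say what power is attainable. The tests are randomized, and for a general $\phi$ we give no efficient algorithm for (\ref{T}).
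\item The rate in Theorem 2 is slow. We claim neither that it is sharp nor that it is numerically useful at small $n$.
\item Under arbitrary dependence, Corollary 1 holds for $p=o(n^2)$ and fails when $\log p$ is of order $n$. We do not know whether it holds for every $\Theta$ between these two ranges.
\end{itemize}

\section*{Appendix: Technical Details}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Let $e_a(y)=\exp(a'y-|a|^2/2)$, and let $\gamma_\theta$ denote the law $N(\theta,I_p)$. For a $k$-linear form $c$, write $\|c\|$ for its Hilbert--Schmidt norm and $\|c\|_M^2=\langle c,M^{\otimes k}c\rangle$. For a random variable, $\|\cdot\|_q$ is the $L^q$ norm.

Given $f$ and $\theta$, put $c_k=D^k\bar f(\theta)$. Parseval's identity for the Hermite expansion of $f(\theta+\cdot)$ reads
\begin{equation}\label{pars}
\E f(Z+\theta)^2=\sum_{k\ge0}\|c_k\|^2/k! .
\end{equation}
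We use two standard identities for a Poisson process with finite intensity $\nu$, the second being Mecke's formula. Both hold whenever the terms are absolutely integrable:
\begin{equation}\label{poi}
\E\prod_{x\in\omega}g(x)=\exp\int(g-1)\,d\nu,\qquad
\E\sum_{x\in\omega}g(x)H(\omega)=\int g(x)\,\E H(\omega\cup\{x\})\,\nu(dx).
\end{equation}
We also use the following inequality (Rio, 2009). If $V_0,V_1\in L^3$ and $\E(V_1\mid V_0)=0$, then
\begin{equation}\label{rio}
\|V_0+V_1\|_3^2\le\|V_0\|_3^2+2\|V_1\|_3^2 .
\end{equation}

\subsection*{A.1. Proof of Proposition 1}

For $f=e_a$ we have $\bar f(\theta)=e^{a'\theta}$. Hence $c_k=e^{a'\theta}a^{\otimes k}$ and $\T e_a(\omega)=\prod_{x\in\omega}(1+a'x)$. By (\ref{poi}),
\begin{equation}\label{ker}
\E\,\T e_a=e^{a'\theta},\qquad \E(\T e_a\,\T e_b)=e^{(a+b)'\theta}e^{a'Mb}.
\end{equation}
Expand $e^{a'Mb}$ as a power series. For every finite linear combination $f$ of the functions $e_a$, this gives
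\begin{equation}\label{iso}
\E\,\T f=\bar f(\theta),\qquad \E(\T f)^2=\sum_k\|c_k\|_M^2/k!\le\E f(Z+\theta)^2 .
\end{equation}
The inequality uses $M^{\otimes k}\le I$ and (\ref{pars}).

These combinations are dense in $L^2(\gamma_0+\gamma_\theta)$, because a function orthogonal to all of them defines a signed measure whose Laplace transform vanishes. Given a bounded $f$, take combinations $f_l\to f$ in that space. By (\ref{iso}), $\T f_l(\omega)$ is a Cauchy sequence in mean square. By (\ref{pars}) at $\theta=0$, we have $D^k\bar f_l(0)\to D^k\bar f(0)$ for each $k$. Since (\ref{T}) is a finite sum, $\T f_l(\omega)\to\T f(\omega)$ for every $\omega$. The two limits agree, so (\ref{iso}) holds for $f$. \hfill$\square$

\subsection*{A.2. Proof of Proposition 2}

The following lemma is a vector form of the invariance principle of Mossel, O'Donnell and Oleszkiewicz (2010). We include the proof to show that $p$ plays no role.

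\medskip
\noindent\textbf{Lemma 1.} {\it Let $w_1,\dots,w_N$ be independent centered vectors, and let $g_1,\dots,g_N$ be independent centered Gaussian vectors with the same covariances. Suppose that for some $\sigma\ge1$, both $\|u'w_i\|_3$ and $\|u'g_i\|_3$ are at most $\sigma|u|/\sqrt N$ for all $u$ and $i$. Let
\[
P_L(w)=\sum_{S\subset\{1,\dots,N\},\ |S|\le L}c_{|S|}[w_i:i\in S],
\]
where the $c_k$ are symmetric forms with $\sum_k\|c_k\|^2/k!\le1$. Then for every $1$-Lipschitz function $h$,}
\[
|\E h\{P_L(w)\}-\E h\{P_L(g)\}|\le C\{L(2\sigma^2)^L\}^{1/2}N^{-1/6}.
\]

\noindent\textit{Proof.} Take the two sequences to be independent, and let each $v_i$ be either $w_i$ or $g_i$. We claim that for arbitrary multilinear forms $A_S$,
\begin{equation}\label{hyper}
\Big\|\sum_SA_S[v_i:i\in S]\Big\|_3^2\le\sum_S(2\sigma^2/N)^{|S|}\|A_S\|^2 .
\end{equation}
Write the sum as $Q_0+\sum_{j=1}^pQ_jv_{lj}$, where $v_l$ is the last vector that occurs and $Q_0,\dots,Q_p$ depend only on earlier vectors. Apply (\ref{rio}), then the moment assumption conditionally on the $Q_j$, then Minkowski's inequality. The squared norm is at most
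\[
\|Q_0\|_3^2+\frac{2\sigma^2}N\Big\|\sum_{j\ge1}Q_j^2\Big\|_{3/2}\le\|Q_0\|_3^2+\frac{2\sigma^2}N\sum_{j\ge1}\|Q_j\|_3^2 .
\]
Induction on $l$ proves (\ref{hyper}).

Let $R_i$ be the sum of the terms of $P_L(v)$ that involve $v_i$. By (\ref{hyper}),
\[
\|R_i\|_3^2\le\sum_{k=1}^L\binom{N-1}{k-1}\Big(\frac{2\sigma^2}N\Big)^k\|c_k\|^2\le\frac{L(2\sigma^2)^L}N .
\]
Let $h_s$ be the convolution of $h$ with $N(0,s^2)$, so that $|h_s-h|\le s$ and $|h_s'''|\le C/s^2$. Replace $w_i$ by $g_i$ one index at a time. At step $i$, expand $h_s$ to second order around $P_L(v)-R_i$, which does not involve $v_i$. As $R_i$ is linear in $v_i$, the terms of order at most two have the same expectation for $w_i$ and for $g_i$. Summing the third-order remainders bounds the difference in the lemma by
\[
2s+Cs^{-2}N^{-1/2}\{L(2\sigma^2)^L\}^{3/2}.
\]
Take $s=\{L(2\sigma^2)^L\}^{1/2}N^{-1/6}$. \hfill$\square$

\medskip
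We now prove Proposition 2. We may assume $\tau\le1$. Let $N=\lfloor\tau^{-2}\rfloor$ and $L=1+\lfloor(\log N)/12\rfloor$.

\medskip
\noindent\textit{Splitting the process.} Assign each point of $\omega$ to one of $N$ classes, independently and uniformly. This gives independent Poisson processes $\omega_1,\dots,\omega_N$ with intensity $\nu/N$. The vectors
\[
w_i=\sum_{x\in\omega_i}x-\theta/N
\]
are independent and centered, with covariance $M/N$.

Let $|u|=1$, $\xi=u'w_i$ and $q(t)=t|t|$, so that $|q(t+y)-q(t)|\le2|t||y|+y^2$. By (\ref{poi}),
\[
\E|\xi|^3=\E\,\xi q(\xi)=\frac1N\int u'x\ \E\{q(\xi+u'x)-q(\xi)\}\,\nu(dx)\le\frac{2\E|\xi|+\tau}N\le3N^{-3/2}.
\]
Independent vectors $g_i\sim N(0,M/N)$ obey the same bound. So Lemma 1 applies with $\sigma=3^{1/3}$, for which $2\sigma^2<5$.

\medskip
\noindent\textit{A Gaussian counterpart.} Put $W=\sum_ig_i$, and let $W^*\sim N(0,I_p-M)$ be independent of the $g_i$. Define
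\[
f^*=\E\{f(\theta+W+W^*)\mid W\}.
\]
For an oracle test we have $0\le\phi^*\le1$ and $\E\phi^*=\E\phi(Z+\theta)$.

\medskip
\noindent\textit{Multilinear approximation.} Let $P^f(w)=\sum_Sc_{|S|}[w_i:i\in S]$, summed over all $S\subset\{1,\dots,N\}$, with $c_k=D^k\bar f(\theta)$. For $f=e_b$ this equals $e^{b'\theta}\prod_i(1+b'w_i)$. By (\ref{poi}),
\[
\E\Big\{(1+b'w_i)\prod_{x\in\omega_i}(1+a'x)\Big\}=e^{a'\theta/N}(1+a'Mb/N).
\]
Multiplying over $i$ gives
\begin{equation}\label{ker2}
\E\{\T e_a\,P^{e_b}(w)\}=e^{(a+b)'\theta}(1+a'Mb/N)^N=\E\{P^{e_a}(w)P^{e_b}(w)\}.
\end{equation}
Combine (\ref{ker}) and (\ref{ker2}), and expand in powers of $a'Mb$. For linear combinations $f$ of the $e_a$, we obtain
\begin{equation}\label{gap}
\E\{\T f-P^f(w)\}^2=\sum_k\Big\{\frac1{k!}-\binom NkN^{-k}\Big\}\|c_k\|_M^2 .
\end{equation}

Next, $e_a^*=e^{a'\theta}\prod_i\exp\{a'g_i-a'Ma/(2N)\}$. Direct calculation shows that (\ref{ker}) and (\ref{ker2}) remain true with $e_a^*$ in place of $\T e_a$ and $g$ in place of $w$. Hence $\E\{f^*-P^f(g)\}^2$ also equals the right side of (\ref{gap}). Both identities extend to $f=\phi$ by the density argument of Section A.1, since all their terms are continuous in $f\in L^2(\gamma_0+\gamma_\theta)$.

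For $f=\phi$, (\ref{pars}) gives $\sum_k\|c_k\|^2/k!\le1$. Also $\|c_k\|_M^2\le(1-\epsilon)^k\|c_k\|^2$, and the coefficient in (\ref{gap}) lies between $0$ and $\min(1,k^2/N)/k!$. So (\ref{gap}) is at most $L^2/N+(1-\epsilon)^L$. The terms of $P^\phi$ are orthogonal, and those with $|S|>L$ have total mean square at most $(1-\epsilon)^L$. Therefore
\[
\|\T\phi-P_L(w)\|_2+\|\phi^*-P_L(g)\|_2\le2LN^{-1/2}+4(1-\epsilon)^{L/2}.
\]

\medskip
\noindent\textit{Conclusion.} Apply Lemma 1 with $h=\cl$, and use $\cl(\phi^*)=\phi^*$ and $L5^L\le e^{2L}$. We get
\[
|\E\cl(\T\phi)-\E\phi(Z+\theta)|\le C\{LN^{-1/2}+e^{-\epsilon L/2}+e^LN^{-1/6}\}\le CN^{-\epsilon/24}.
\]
Since $N\ge\tau^{-2}/2$, the proposition follows. \hfill$\square$

\subsection*{A.3. Proofs of Theorems 1 and 2}

Extend the sample to an infinite i.i.d.\ sequence, and form $\omega$ as in Step 2 even when some $N_b$ exceeds $n$. Chernoff's bound gives
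\[
\Pp(N_b>n)\le\exp[n\{\epsilon+\log(1-\epsilon)\}]\le e^{-\epsilon^2n/2}.
\]
So $T=\T\phi(\omega)$ outside an event of probability at most $Be^{-\epsilon^2n/2}$.

The points from one block form a Poisson process, and by (C1) these $B$ processes are independent. Their union $\omega$ is thus a Poisson process. Its intensity satisfies $\int x\,\nu(dx)=\sqrt m\,\Gamma^{-1}\mu=\theta$. By (C1) and (\ref{cost}),
\[
u'Mu=\frac m\lambda\sum_b\E(u'\Pi_b\Gamma^{-1}X)^2\le\frac{m(1+\delta^2)}\lambda\sum_b|\Pi_bu|^2\le(1-\epsilon)|u|^2 .
\]
Proposition 1, applied to $\phi$ and to $1-\phi$, yields
\[
\E(\T\phi)^2\le\beta_\phi(\mu),\qquad\E(1-\T\phi)^2\le1-\beta_\phi(\mu).
\]
Theorem 1 follows from Markov's inequality.

Now assume (C2). Using $(\kappa+\delta)^2\le(1+\kappa^2)(1+\delta^2)$ and $\lambda\ge n/2$,
\[
\int|u'x|^3\nu(dx)\le\frac{m^{3/2}(\kappa+\delta)^3}{\lambda^2}\sum_b|\Pi_bu|^3\le\frac{(1+\kappa^2)^{3/2}}{\sqrt\lambda}|u|^3\le\frac{4\kappa^3}{\sqrt n}|u|^3 .
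\]
Proposition 2 with $\tau=4\kappa^3/\sqrt n$ gives Theorem 2. \hfill$\square$

\subsection*{A.4. Proofs of Theorem 3 and Corollary 1}

After multiplying the data by $\Gamma^{-1}$, we may assume $\Gamma=I_p$. Put $\epsilon=\eta/4$. We use Hoeffding's bound: among $K$ independent events of probability at most $1/4$, at least half occur with probability at most $e^{-K/8}$.

\medskip
\noindent\textit{Part (1).} We build a pilot estimate by the median device of Nemirovsky and Yudin (1983). Divide the first $\lfloor\epsilon n\rfloor$ observations into as many groups of size $\lceil36d/\epsilon\rceil$ as possible, say $K$ groups. Fix a block. By Chebyshev's inequality, each group mean lies within $r=\sqrt\epsilon/3$ of $\Pi_b\mu$ with probability at least $3/4$.

Select the group mean that is the center of the smallest ball containing more than half of the group means. If more than half lie within $r$ of $\Pi_b\mu$, this ball has radius at most $2r$ and contains one of them. Its center is then within $3r$ of $\Pi_b\mu$. Assembling the blocks gives $\hat\mu$ with
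\[
\Pp\big\{\max_b|\Pi_b(\hat\mu-\mu)|^2>\epsilon\big\}\le Be^{-K/8}=o(1).
\]

Condition on $\hat\mu$. Apply Theorem 2 to the remaining $n_1\ge(1-\epsilon)n$ vectors $X_i-\hat\mu$ and to the oracle test $\phi(\cdot+\sqrt m\,\hat\mu)$. The power of this oracle test at $\mu-\hat\mu$ is $\beta_\phi(\mu)$. Outside the event above, (\ref{cost}) holds because $m(1+\epsilon)\le(1-2\epsilon)n_1$. This proves part (1).

\medskip
\noindent\textit{Part (2).} We add a screening test, as in the power enhancement of Fan, Liao and Yao (2015). Divide the sample into $K=\lfloor n/n_0\rfloor$ groups of size $n_0=\lceil100\sqrt d/\epsilon\rceil$. For each group and block, compute
\[
\{n_0(n_0-1)\}^{-1}\sum_{i\ne j}X_i'\Pi_bX_j .
\]
This has mean $\delta_b^2=|\Pi_b\mu|^2$ and variance at most $4d/n_0^2+4\delta_b^2/n_0$. By Chebyshev's inequality, it exceeds $\epsilon/2$ with probability at most $1/4$ if $\delta_b=0$, and with probability at least $3/4$ if $\delta_b^2>\epsilon$.

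Let $\chi=1$ if in some block more than half of the groups exceed $\epsilon/2$, and let $\chi=0$ otherwise. Then $\E_F\chi\le Be^{-K/8}=o(1)$ when $\mu=0$, and $\E_F\chi\ge1-e^{-K/8}$ when $\delta^2>\epsilon$. When $\delta^2\le\epsilon$, condition (\ref{cost}) holds. So $\psi=\max\{\cl(T),\chi\}$ has the required properties, by Theorem 2. Without (C2), use Theorem 1 and the indicator of $T>1/2$ in place of $\cl(T)$.

\medskip
\noindent\textit{Corollary 1.} The upper bound holds because $\F$ contains every $N(\mu,\Sigma_0)$. For the lower bound, apply part (2) with $m=(1-\eta)n$ to a level-$\alpha$ oracle test whose minimum power is within $1/n$ of the maximin power. The resulting test has size at most $\alpha+o(1)$. Multiplying it by a suitable factor $1-o(1)$ gives it level $\alpha$. \hfill$\square$

\subsection*{A.5. Proof of Theorem 4}

We use two-point laws, as in the univariate lower bounds of Devroye et al.\ (2016). Fix $0<s\le1/4$ with $2s^2<\liminf n^{-1}\log p$. Put
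\[
p_0=\lfloor e^{2s^2n}\rfloor,\qquad t=2\sinh s,\qquad q=1/(1+e^{2s}).
\]
Let $\Theta$ consist of the $p_0$ vectors with one of the first $p_0$ coordinates equal to $t$ and all other coordinates zero.

Choose $\eta>0$ with $\sqrt{1-\eta}\,\sinh s>s$, and let $m=(1-\eta)n$. The oracle signal $\sqrt m\,t$ exceeds $\sqrt{2\log p_0}$ by an amount of order $\sqrt n$. Reject when the largest of the first $p_0$ coordinates exceeds the midpoint of these two numbers. Both errors of this oracle test tend to zero, which proves the first claim.

Let $F_0$ put masses $q$ and $1-q$ on $e^s$ and $-e^{-s}$, and let $F_1$ have the masses reversed. Their means are $0$ and $t$, and both variances are $1$. The Kullback--Leibler divergence of $F_1$ from $F_0$ is $2s\tanh s<2s^2$.

Under the null, let the coordinates be independent with law $F_0$. Under alternative $j\le p_0$, change coordinate $j$ to $F_1$. All centered coordinates are bounded by $e^s$ in absolute value. By (\ref{rio}), these laws satisfy (C2), since $\sqrt2e^s<2$. Hence they belong to $\F$.

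Let $\ell_j$ be the likelihood ratio of the sample under alternative $j$. Under the null, the $\ell_j$ are i.i.d.\ with mean one. Fix $\rho\in(2s\tanh s,2s^2)$ and put $\tilde\ell_j=\ell_j1\{\ell_j\le e^{\rho n}\}$. By the law of large numbers,
\[
\E_0(\ell_j-\tilde\ell_j)=\Pp_j(\ell_j>e^{\rho n})\to0 .
\]
The null variance of $p_0^{-1}\sum_j\tilde\ell_j$ is at most $e^{\rho n}/p_0\to0$. Thus $\E_0|p_0^{-1}\sum_j\ell_j-1|\to0$, and every level-$\alpha$ test has average power at most $\alpha+o(1)$. This proves the second claim.

The same two arguments show that $\{1+o(1)\}2\log p_0/t^2$ Gaussian observations suffice, while the two-point laws need at least $\{1-o(1)\}\log p_0/(2s\tanh s)$. The ratio is $\sinh(2s)/(2s)=1+t^2/6+O(t^4)$, and $\delta=t$. This justifies the remark after the theorem. \hfill$\square$

\subsection*{A.6. Proof of Theorem 5}

Let $\Sigma_0$ be the first symmetric rational matrix, in a fixed enumeration, that lies between $(1+\eta/2)\hat\Sigma$ and $(1+\eta)\hat\Sigma$. By (C3), with probability tending to one uniformly over $\mathcal G$,
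\begin{equation}\label{sand}
\Sigma\le\Sigma_0\le(1+2\eta)\Sigma .
\end{equation}
Put $m=(1-2\eta)n$. For each of the countably many values of $\Sigma_0$, choose a level-$\alpha$ oracle test whose minimum power on $\Theta$ is at least $\beta^*(\Theta,\Sigma_0/m)-1/n$.

Condition on $\hat\Sigma$. On the event (\ref{sand}), the remaining $n_1\ge(1-\eta)n$ observations satisfy (C1) with $B=1$ and (C2). Also $m\le(1-\eta)n_1$. So Theorem 3(2) applies, with error terms that do not depend on $\Sigma_0$ or on the oracle test. Finally, (\ref{sand}) gives $\Sigma_0/m\le\Sigma/\{(1-4\eta)n\}$, and $\beta^*(\Theta,V)$ is nonincreasing in $V$. \hfill$\square$

\subsection*{A.7. Proofs of Propositions 3 and 4}

\noindent\textit{Proposition 3.} Assume $\Gamma=I_p$, and put $\epsilon=\eta/6$ and $d=\lceil k/\epsilon\rceil$. Apply the pilot estimate of Section A.4 to each coordinate separately, with groups of size $\lceil36d/\epsilon\rceil$. Since $k\log p=o(n)$, all coordinates have error at most $\sqrt{\epsilon/d}$ with probability tending to one. After centering as in Section A.4, we may assume that $\max_j\mu_j^2\le\epsilon/d$ and that $n_1\ge(1-\epsilon)n$ observations remain.

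For $1-d\le l\le p-1$, let $\Pi_l$ project onto the window $\{l+1,\dots,l+d\}\cap\{1,\dots,p\}$. Then $\sum_l\Pi_l=dI_p$ and $|\Pi_l\mu|^2\le\epsilon$. Form $d+k$ groups of $n_0=\lfloor n_1/(d+k)\rfloor$ observations, and assign window $l$ to the group numbered $l$ modulo $d+k$. Windows assigned to the same group are separated by at least $k$ coordinates. Hence the data used by the different windows are mutually independent.

Put $\lambda_0=(1-\epsilon)n_0$ and $\lambda=d\lambda_0$, so that $\lambda\ge\{1-3\epsilon-o(1)\}n$. For each window, take an independent Poisson$(\lambda_0)$ number of observations from its group, and form the points $(\sqrt m/\lambda)\Pi_lX_i$. The probability that some window runs out of observations is at most $(p+d)e^{-\epsilon^2n_0/2}=o(1)$.

As in Section A.3, the union of these points is coupled to a Poisson process with $\theta=\sqrt m\,\mu$. For large $n$ it satisfies
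\[
M\le\frac{m(1+\epsilon)}\lambda I_p\le(1-\epsilon)I_p,\qquad
\int|u'x|^3\nu(dx)\le\frac{m^{3/2}(\kappa+1)^3}{\lambda^2}|u|^3 .
\]
Here we used $\sum_l|\Pi_lu|^2=d|u|^2$ and $\sum_l|\Pi_lu|^3\le d|u|^3$. Proposition 2 completes the proof. \hfill$\square$

\medskip
\noindent\textit{Proposition 4.} Condition on $\hat\Sigma$. By (C3) we may assume that $A=\Sigma^{1/2}\hat\Sigma^{-1}\Sigma^{1/2}$ satisfies $\|A-I_p\|_{\rm op}\to0$. Expand $U$ in the vectors $w_i=\Sigma^{-1/2}(X_i-\mu)/\sqrt{n_1}$.

The constant term tends to $(1-\eta)\Delta$. The linear term has variance $O(n\mu'\Sigma^{-1}\mu/p)\to0$. The quadratic term is $\sum_{i<j}c_2[w_i,w_j]$, where
\[
\frac{\|c_2\|^2}2=\frac{n_1\tr(A^2)}{(n_1-1)p}\to1 .
\]
By Lemma 1 with $L=2$ and $\sigma=\kappa$, applied after a bounded rescaling, we may replace the $w_i$ by Gaussian vectors. The result is a centered Gaussian quadratic form whose variance tends to one and whose eigenvalues are uniformly $O(p^{-1/2})$. It converges to $N(0,1)$ by Lyapunov's theorem. \hfill$\square$

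\section*{References}
\begin{description}
\item Abdalla, P., Paouris, G. and Vershynin, R. (2026), ``On the Geometry of Gaussian Mean Shift Detection'', arXiv:2611.14264.
\item Avella-Medina, M., Battey, H., Fan, J. and Li, Q. (2018), ``Robust Estimation of High-Dimensional Covariance and Precision Matrices'', \textit{Biometrika}, 105, 271--284.
\item Bai, Z. and Saranadasa, H. (1996), ``Effect of High Dimension: By an Example of a Two Sample Problem'', \textit{Statistica Sinica}, 6, 311--329.
\item Bartl, D. and Mendelson, S. (2025), ``Uniform Mean Estimation via Generic Chaining'', arXiv preprint.
\item Bentkus, V. (2003), ``On the Dependence of the Berry--Esseen Bound on Dimension'', \textit{Journal of Statistical Planning and Inference}, 113, 385--402.
\item Bickel, P. J. and Levina, E. (2008), ``Regularized Estimation of Large Covariance Matrices'', \textit{The Annals of Statistics}, 36, 199--227.
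\item Cai, T., Liu, W. and Xia, Y. (2014), ``Two-Sample Test of High Dimensional Means under Dependence'', \textit{Journal of the Royal Statistical Society: Series B}, 76, 349--372.
\item Chen, S. X., Li, J. and Zhong, P.-S. (2019), ``Two-Sample and ANOVA Tests for High Dimensional Means'', \textit{The Annals of Statistics}, 47, 1443--1474.
\item Chen, S. X. and Qin, Y.-L. (2010), ``A Two-Sample Test for High-Dimensional Data with Applications to Gene-Set Testing'', \textit{The Annals of Statistics}, 38, 808--835.
\item Chernozhukov, V., Chetverikov, D. and Kato, K. (2017), ``Central Limit Theorems and Bootstrap in High Dimensions'', \textit{The Annals of Probability}, 45, 2309--2352.
\item Delaigle, A., Hall, P. and Jin, J. (2011), ``Robustness and Accuracy of Methods for High Dimensional Data Analysis Based on Student's $t$-Statistic'', \textit{Journal of the Royal Statistical Society: Series B}, 73, 283--301.
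\item Devroye, L., Lerasle, M., Lugosi, G. and Oliveira, R. I. (2016), ``Sub-Gaussian Mean Estimators'', \textit{The Annals of Statistics}, 44, 2695--2725.
\item Donoho, D. and Jin, J. (2004), ``Higher Criticism for Detecting Sparse Heterogeneous Mixtures'', \textit{The Annals of Statistics}, 32, 962--994.
\item Dynkin, E. B. and Mandelbaum, A. (1983), ``Symmetric Statistics, Poisson Point Processes, and Multiple Wiener Integrals'', \textit{The Annals of Statistics}, 11, 739--745.
\item Fan, J., Liao, Y. and Yao, J. (2015), ``Power Enhancement in High-Dimensional Cross-Sectional Tests'', \textit{Econometrica}, 83, 1497--1541.
\item Fang, X. and Koike, Y. (2024), ``Large-Dimensional Central Limit Theorem with Fourth-Moment Error Bounds on Convex Sets and Balls'', \textit{The Annals of Applied Probability}, 34, 2065--2106.
\item Hall, P. and Jin, J. (2010), ``Innovated Higher Criticism for Detecting Sparse Signals in Correlated Noise'', \textit{The Annals of Statistics}, 38, 1686--1732.
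\item Halmos, P. R. (1946), ``The Theory of Unbiased Estimation'', \textit{The Annals of Mathematical Statistics}, 17, 34--43.
\item Ingster, Yu. I. and Suslina, I. A. (2003), \textit{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}, New York: Springer.
\item Kock, A. B. and Preinerstorfer, D. (2025), ``High-Dimensional Gaussian Approximations for Robust Means'', arXiv preprint.
\item Kotekal, S. and Gao, C. (2021), ``Minimax Rates for Sparse Signal Detection under Correlation'', arXiv:2110.12966.
\item Kunisky, D. (2024), ``Low Coordinate Degree Algorithms I: Universality of Computational Thresholds for Hypothesis Testing'', arXiv preprint.
\item Last, G. and Penrose, M. D. (2011), ``Poisson Process Fock Space Representation, Chaos Expansion and Covariance Inequalities'', \textit{Probability Theory and Related Fields}, 150, 663--690.
\item Li, J., Qiu, Y. and Li, L. (2017), ``A Neighborhood-Assisted Hotelling's $T^2$ Test for High-Dimensional Means'', arXiv preprint.
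\item Li, Y., Pan, G. and Zhou, W. (2026), ``When Is Hotelling's $T^2$ Asymptotically $F$-Distributed?'', arXiv:2610.12903.
\item Lou, M., Bresler, G. and Pananjady, A. (2024), ``Computationally Efficient Reductions between Some Statistical Models'', arXiv preprint.
\item Lugosi, G. and Mendelson, S. (2019), ``Near-Optimal Mean Estimators with Respect to General Norms'', \textit{Probability Theory and Related Fields}, 175, 957--973.
\item Mossel, E., O'Donnell, R. and Oleszkiewicz, K. (2010), ``Noise Stability of Functions with Low Influences: Invariance and Optimality'', \textit{Annals of Mathematics}, 171, 295--341.
\item Nemirovsky, A. S. and Yudin, D. B. (1983), \textit{Problem Complexity and Method Efficiency in Optimization}, New York: Wiley.
\item Rio, E. (2009), ``Moment Inequalities for Sums of Dependent Random Variables under Projective Conditions'', \textit{Journal of Theoretical Probability}, 22, 146--163.
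\item Rotar', V. I. (1979), ``Limit Theorems for Polylinear Forms'', \textit{Journal of Multivariate Analysis}, 9, 511--530.
\end{description}

\end{document}
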